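\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\Real}{\mathbb R}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Ta}{\mathbf{Ta}}
\newcommand{\Rey}{\mathbf{Re}}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bz}{\mathbf z}
\newcommand{\be}{\mathbf e}
\newcommand{\bp}{\mathbf p}
\newcommand{\bk}{\mathbf k}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\lh}{|\log h|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rema}{Remark}[section]

\begin{document}

\title{On chaos near the Couette flow between rotating cylinders\\ at all large Reynolds numbers}
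\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the incompressible Navier--Stokes equations between two rotating cylinders, with no-slip walls and no body force. Fix any axial period and any ratio of angular velocities in $[1/3,1)$, and assume that the radii make the Couette flow Rayleigh-unstable. We prove that for \emph{every} sufficiently large Taylor number $\Ta$ there is a compact invariant set of smooth solutions with positive topological entropy. The entropy is at least $c\,\Ta^{1/4}(\log\Ta)^{-4}$ per viscous time. The result is uniform as the walls become flat and the laminar flow becomes the plane Couette flow. In that limit it gives a sharp threshold for the streamwise-independent solutions: they all relax if the curvature is below $c\,\Rey^{-2}$, and some remain chaotic forever if it is above $C\,\Rey^{-2}$.
\end{abstract}

\setcounter{tocdepth}{1}
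{\small\tableofcontents}

\section{Introduction}

\subsection{Presentation of the problem}

A fluid of viscosity $\nu$ fills the region $R_1<r<R_2$ between two coaxial cylinders, which turn with angular velocities $\Omega_1>\Omega_2>0$. Its velocity $U$ solves
\begin{equation}\label{NS}
\partial_tU+U\cdot\nabla U+\nabla P=\nu\Delta U,\qquad \nabla\cdot U=0,\qquad U|_{r=R_i}=R_i\Omega_i\,e_\varphi ,
\end{equation}
and $(U,P)$ has period $H$ in the axial variable $z$. Set
\[
d=R_2-R_1,\qquad \eta=R_1/R_2,\qquad \mu=\Omega_2/\Omega_1 .
\]
The laminar solution is the \emph{Couette flow} $r\Omega(r)e_\varphi$, where $\Omega(r)=A+A'/r^2$ and $A=\frac{\mu-\eta^2}{1-\eta^2}\Omega_1$. We assume $\mu<\eta^2$, which is Rayleigh's condition that the angular momentum decrease outwards. The Reynolds and Taylor numbers are
\begin{equation}\label{TaRe}
\Rey=\frac{(\Omega_1-\Omega_2)R_1d}{\nu},\qquad
\Ta=\frac{4|A|\Omega_1d^4}{\nu^2}=\frac{4(\eta^2-\mu)}{\eta(1+\eta)(1-\mu)^2}\,\frac d{R_1}\,\Rey^2 .
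\end{equation}
When the curvature $d/R_1$ tends to zero, the laminar flow becomes the plane Couette flow.

This paper addresses the following question. \textit{\textbf{In a given apparatus, driven only by its walls, do the Navier--Stokes equations have solutions that stay chaotic for all time once $\Rey$ is large? How far from flat must the walls be for this to happen?}}

\subsection{Background and previous work}

For flat walls, the mathematical theory describes the solutions that do not transition. Bedrossian, Germain and Masmoudi \cite{BGM} proved that Sobolev perturbations of size $\Rey^{-3/2}$ of the 3D plane Couette flow are attracted to streamwise-independent solutions, called streaks, and then decay. The size was improved to $\Rey^{-1}$ by Wei and Zhang \cite{WZ}, and by Chen, Wei and Zhang \cite{CWZ} for no-slip walls. The motivation for these results is the transition to turbulence, but they do not describe what happens beyond the threshold.

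The flow between cylinders is the classical setting for that question. Taylor \cite{Taylor} found its linear instability. Ruelle and Takens \cite{RT} proposed that turbulence should be understood as chaotic dynamics of \eqref{NS}, and the experiments of Gollub and Swinney \cite{GS} supported this view. Bifurcation theory has produced steady, periodic and quasi-periodic solutions; see Velte \cite{Velte}, the book of Chossat and Iooss \cite{CI}, and \cite{BGIY} for recent work on small gaps. For chaos there is detailed numerical evidence, for instance \cite{WADMM}.

The proofs of Eulerian chaos that we know of concern other problems. Vakulenko \cite{V1,V2} realized hyperbolic dynamics in convection models with specially designed inhomogeneous data. Torres de Lizaur \cite{TdL} did so for the Euler equations on manifolds of high dimension. The recent preprint \cite{chaotic} obtains positive topological entropy for the Navier--Stokes equations on tori, where a body force is needed to sustain any motion. We know of no earlier proof of positive entropy for \eqref{NS}. In this problem there is no force, boundary datum or geometry to design. Once the apparatus is fixed, only the number $\Ta$ is left, and our result holds for all its large values.

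\subsection{Streak solutions}

The analogue of a streak is an axisymmetric solution. We write these in units adapted to an axial wavenumber $\ell=2\pi n/H$, with $n\in\mathbb N$ to be chosen. Let
\[
h=\frac1{\ell d},\qquad s=\Ta\,h^4,\qquad y=\frac{r-R_1}d\in[0,1],\qquad \zeta=\ell z,\qquad \tau=\nu\ell^2t,
\]
\[
U=\nu\ell\,(u\,e_r+w\,e_z)+\Big(r\Omega+\frac{2|A|}\ell\,\theta\Big)e_\varphi,\qquad D=h\partial_y,\qquad D_*=D+h\rho,\qquad\rho=\frac dr .
\]
Then \eqref{NS} becomes
\begin{equation}\label{main}
\left\{\begin{aligned}
\partial_\tau u&=(DD_*+\partial_\zeta^2)u-Dp+T\theta-(uDu+w\partial_\zeta u)+hsb\,\theta^2,\\
\partial_\tau w&=(D_*D+\partial_\zeta^2)w-\partial_\zeta p-(uDw+w\partial_\zeta w),\\
\partial_\tau\theta&=(DD_*+\partial_\zeta^2)\theta+u-(uD_*\theta+w\partial_\zeta\theta),\\
0&=D_*u+\partial_\zeta w,
\end{aligned}\right.
\end{equation}
with $u=w=\theta=0$ at $y=0,1$. Here $T(y)=s\,g(y)$, $g=\Omega/\Omega_1$ and $b=|A|\rho/\Omega_1$. In terms of $\hat r=r/R_2=\eta+(1-\eta)y$,
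\[
\rho=\frac{1-\eta}{\hat r},\qquad b=\frac{\eta^2-\mu}{(1+\eta)\hat r},\qquad g=\mu+(1-\mu)\frac{\eta^2(1+\hat r)}{(1+\eta)\hat r^2}\,(1-y).
\]
These coefficients are smooth in $(y,\eta)\in[0,1]\times[\sqrt\mu,1]$, including the flat limit $\eta=1$. The function $g$ decreases from $1$ to $\mu$, and $g'<0$.

Since the domain avoids the axis, \eqref{main} is globally well posed, exactly as in two dimensions. It defines a continuous, smoothing semiflow $\mathcal S_t$ on $L^2$. For small $\Ta$ the dynamics is trivial. This is elementary, and a proof is in Appendix \ref{app}.

\begin{prop}[Relaxation of streaks]\label{prop:small}
There is $c=c(\mu)>0$ such that, if $\Ta\le c$, every axisymmetric solution of \eqref{NS} converges to the Couette flow in $L^2$.
\end{prop}

\subsection{Linear effects}\label{sec:lin}

\subsubsection{Lift up and centrifugal feedback}
The term $u$ in the equation for $\theta$ is the lift-up effect, by which rolls create streaks. Between flat walls there is no feedback, and the growth is transient. Curvature adds the term $T\theta$, by which streaks drive rolls. If we freeze $y$ and drop the $O(h)$ terms, a wave $e^{\lambda\tau+i(my/h+j\zeta)}$ obeys
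\begin{equation}\label{disp}
(\lambda+K^2)^2K^2=Tj^2,\qquad K^2=m^2+j^2 .
\end{equation}

\subsubsection{Marginal waves}
If $T<j^4$, the harmonic $j$ is damped. If $T>j^4$, there are waves with $\lambda=0$, and their radial wavenumbers are $\pm m_j$, where
\[
m_j(T)=\big((Tj^2)^{1/3}-j^2\big)^{1/2}.
\]
We will have $81<T(y)<249$ for all $y$, so that exactly the harmonics $j=1,2,3$ carry marginal waves. Their phases are $\pm S_j/h$, with
\[
S_j(y)=\int_0^ym_j(T(y'))\,dy' .
\]
Reflection at the two walls quantizes these waves. Near $\lambda=0$, each of the three harmonics has a ladder of real eigenvalues with spacing of order $h$. The position of the ladder is determined by $S_j(1)/h$ modulo $\pi$.

\subsubsection{Resonance}
Three marginal waves interact strongly only where their radial wavenumbers cancel.

\begin{lemma}\label{lem:res}
On $81<T\le249$, the function $m_1-m_2-m_3$ has negative derivative and vanishes at a point $T_*\in(81,83)$. The functions $m_2-m_1-m_3$, $m_3-m_1-m_2$ and $2m_1-m_2$ do not vanish.
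\end{lemma}

\begin{proof}
We have $m_j^2=j^{2/3}T^{1/3}-j^2$ with $4.3<T^{1/3}<6.3$. These affine functions of $T^{1/3}$ satisfy $m_2^2<m_1^2+m_3^2$, $m_3<m_1$ and $m_2<2^{2/3}m_1$. This gives the second claim. Since $m_j'$ is proportional to $j^{2/3}/m_j$, it also gives $m_1'<m_2'$. Finally, $m_1-m_2-m_3$ is $0.13\ldots$ at $T=81$ and $-0.14\ldots$ at $T=83$.
\end{proof}

\subsection{Statement of results}

We write $h_{\rm top}(\mathcal K)$ for the topological entropy of $\mathcal S_t$ on a compact invariant set $\mathcal K\subset L^2$, per unit of the physical time $t$.

\begin{theo}\label{thm}
Let $\mu\in[1/3,1)$ and $H/d>0$. There exist $\Ta_0$ and $c>0$, depending only on $\mu$ and $H/d$, with the following property. For every $\eta\in(\sqrt\mu,1)$ and every $\Ta\ge\Ta_0$, the equations \eqref{NS} have a compact invariant set $\mathcal K$ of smooth axisymmetric solutions such that
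\[
h_{\rm top}(\mathcal K)\ \ge\ c\,\frac{\nu}{d^2}\,\frac{\Ta^{1/4}}{(\log\Ta)^4}.
\]
\end{theo}

Combining the theorem with \eqref{TaRe} and Proposition \ref{prop:small} gives a sharp threshold.

\begin{cor}\label{cor}
Fix $\mu\in[1/3,1)$ and $H/d$, and let $\eta^2\ge(1+\mu)/2$. There are constants $c,C>0$ such that
\begin{align*}
d/R_1\le c\,\Rey^{-2}\quad&\Longrightarrow\quad\text{all streaks converge to the Couette flow},\\
d/R_1\ge C\,\Rey^{-2}\quad&\Longrightarrow\quad\text{the streak dynamics has positive topological entropy}.
\end{align*}
\end{cor}

\begin{rema}
By the variational principle, \eqref{NS} has ergodic stationary statistical solutions of positive entropy. Moreover, the entropy of the global attractor of the axisymmetric equations, measured in viscous time units, tends to infinity with $\Rey$.
\end{rema}

\begin{rema}
The theorem has three limitations.
\begin{itemize}
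\item It does not cover exactly flat walls. There the Couette flow is linearly stable, and we do not prove the existence of chaos. The exponent in Corollary \ref{cor} corresponds to a force of size $\Rey^{-2}$ on the rolls, which sustains rolls at the threshold size $\Rey^{-1}$ of \cite{WZ,CWZ}.
\item The set $\mathcal K$ lies close to the Couette flow, which is linearly unstable in this regime. We do not claim that $\mathcal K$ is an attractor.
\item The condition $\mu\ge1/3$ keeps turning points out of the gap. We expect it to be unnecessary.
\end{itemize}
\end{rema}

\subsection{Brief discussion of the results and new ideas}

The usual way to find chaos in a PDE is to unfold a degenerate bifurcation. This requires several adjustable parameters, and it gives chaos only in a small region of parameter space. Here no physical parameter may be adjusted. The main idea is to use the \emph{integer} $n$ instead. About $\Ta^{1/4}$ values of $n$ are admissible. As $n$ runs through them, the quantization phases of the three harmonics become jointly equidistributed. So for every large $\Ta$, some $n$ places three eigenvalues where we want them, up to a small fraction of the spectral spacing.

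The price is that we cannot let the amplitude tend to zero with the other parameters fixed. The spectral gap is $O(h)$, the number of unstable modes is unbounded, and the mean flow relaxes more slowly than the chaos evolves. The resolvent has norm at least $h^{-1}$ and the solution has size about $h^{1/2}$, so a direct perturbation argument fails by a factor $h^{-1/2}$. We recover this factor from oscillation, using spaces in which the product of two marginal waves gains $h^{1/2}$ by stationary phase.

The three amplitudes then obey the equations of a rigid body with linear growth and damping, up to a small error that is nonlocal in time. Chaos in resonant triads, and its description by one-dimensional maps, is familiar in the physics literature \cite{VR,HP}. We give a proof by hand for the system that arises here. It uses covering relations in the spirit of \cite{ZG}, so the nonlocal error needs only to be small and continuous. The WKB reduction is classical \cite{Wasow}.

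\section{Preliminaries and outline of the proof}

\subsection{Notations}

Fix $\mu$ and $H/d$, and a compact interval
\[
J\subset\big(\max(81/\mu,\,T_*),\ T_*/\mu\big)
\]
with nonempty interior. We always take $s\in J$. Then $81<T(y)<249$ on $[0,1]$, and $T(y_*)=T_*$ at exactly one point $y_*\in(0,1)$. We set
\[
S_*=(S_1-S_2-S_3)(y_*),\qquad \Lambda_j=\int_0^1\frac{dy}{3m_j},\qquad \epsilon=(\log\Ta)^{-4}.
\]
Note that $h\approx\Ta^{-1/4}$, so that $\epsilon\approx\lh^{-4}$. Implicit constants are independent of $h$, of $s\in J$ and of $\eta\in[\sqrt\mu,1]$. Throughout, $h$ is small.

We work with fields $\bu=(u,w,\theta)$ that are $2\pi$-periodic in $\zeta$, with $u,\theta$ even and $w$ odd. This class is invariant under \eqref{main}. A vector $\bu_j(y)\in\mathbb C^3$ \emph{in harmonic $j$} stands for the field $(u_j\cos j\zeta,\,w_j\sin j\zeta,\,\theta_j\cos j\zeta)$. In harmonic $0$, a divergence-free field that vanishes on the walls has only the component $\theta_0$.

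Lebesgue norms are taken over $y\in(0,1)$ and one period in $\zeta$. The norms $H^k$ are defined with the derivatives $D$ and $\partial_\zeta$. We use the pointwise product
\[
\langle\bu,\tilde\bu\rangle_T=u\bar{\tilde u}+w\bar{\tilde w}+T\theta\bar{\tilde\theta}.
\]

We write \eqref{main} as $\partial_\tau\bu=\cL\bu+\mathbb PB(\bu,\bu)$, where $\mathbb P$ is the Leray projection and
\[
B(\bu,\tilde\bu)=-\big(uD\tilde u+w\partial_\zeta\tilde u-hsb\,\theta\tilde\theta,\ \ uD\tilde w+w\partial_\zeta\tilde w,\ \ uD_*\tilde\theta+w\partial_\zeta\tilde\theta\big).
\]
The operator $\cL$ is sectorial, has compact resolvent and preserves each harmonic. We write $R(\lambda)=(\lambda-\cL)^{-1}\mathbb P$.

\subsection{Functional spaces}

For $j\le3$, the marginal wave $e^{\pm iS_j/h}$ in harmonic $j$ has polarization
\[
\be_j^\pm=\big(j/K_j,\ \mp im_j/K_j,\ T^{-1/2}\big),\qquad K_j=(Tj^2)^{1/6}.
\]
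We measure its amplitude in the algebra norm
\[
\norm a_{\mathcal A}=\norm a_\infty+h^{1/2}\norm{a'}_2+\int_0^1\omega\,|a'|\,dy,\qquad \omega(y)=\frac{h^{1/2}}{h^{1/2}+|y-y_*|}.
\]
We will use that
\begin{equation}\label{omega}
\norm\omega_\infty\le1,\qquad\norm\omega_1\lesssim h^{1/2}\lh .
\end{equation}

The solution space $X$ consists of the divergence-free fields that vanish on the walls and can be written as
\begin{equation}\label{decomp}
\bu=\sum_{j\le3,\,\pm}a_j^\pm\,e^{\pm iS_j/h}\,\be_j^\pm+\bv+(0,0,\theta_0),
\end{equation}
where $\bv$ has zero mean in $\zeta$. The norm $\norm\bu_X$ is the infimum, over these decompositions, of
\[
\sum\norm{a_j^\pm}_{\mathcal A}+\norm\bv_\infty+h^{-1/2}\big(\norm\bv_{H^1}+\norm{D_*\theta_0}_2\big).
\]

For a forcing $F$ with zero mean in $\zeta$ and harmonics $F_j$, we set
\begin{gather*}
\norm F_*=\inf_{F=F'+F''}\big(\norm{F'}_\infty+h^{-1/2}\norm{F''}_2\big),\\
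\norm F_Y=\norm F_*+h^{-1/2}\max_{j\le3,\,\pm}\ \sup_y\Big|\int_0^ye^{\pm iS_j/h}F_j\,dy'\Big| .
\end{gather*}
Note that $\norm F_2\lesssim\norm F_Y\lesssim h^{-1/2}\norm F_2$. An integration by parts shows that multiplication by a matrix bounded in $C^1([0,1])$ is bounded on $Y$.

\subsection{The four main propositions}

In Sections \ref{sec:res} and \ref{sec:nl} we construct smooth real functions $\varphi_1,\dots,\varphi_4$ of $(s,\eta)$, which do not depend on $h$. Define
\[
\Phi_j=\frac{S_j(1)}h+\varphi_j\quad(j\le3),\qquad \Phi_4=\frac{S_*}h+\varphi_4 .
\]
For $j\le3$, let $\delta_j\in(-\pi/2,\pi/2]$ be the residue of $\Phi_j$ modulo $\pi$.

\begin{prop}[Linear estimates]\label{prop:lin}
Assume that $|\delta_j|\lesssim\epsilon$ for $j=1,2,3$. Then $\cL$ has, in harmonic $j$, a simple real eigenvalue
\[
\lambda_j=h\,\delta_j/\Lambda_j+O(h^2).
\]
Its spectral projection, composed with $\mathbb P$, is $\Pi_jF=\psi_j(F)\phi_j$, where
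\[
\norm{\phi_j}_X\lesssim1,\qquad|\psi_j(F)|\lesssim h^{1/2}\lh\,\norm F_Y .
\]
Moreover, there is a kernel $\mathcal G(\tau)$, acting on forcings with zero mean in $\zeta$, such that
\begin{equation}\label{green}
\int_{\Real}\norm{\mathcal G(\tau)}_{Y\to X}\,d\tau\lesssim h^{-1/2}\lh^2 .
\end{equation}
For bounded $F$, the field $\bz=\mathcal G*F$ solves $\partial_\tau\bz=\cL\bz+(\mathbb P-\sum\Pi_j)F$ and satisfies $\Pi_j\bz=0$.
\end{prop}

\begin{prop}[Nonlinear estimates]\label{prop:nl}
Let $B_0$ be the mean in $\zeta$ of the third component of $B$, and let $B_{\neq}$ be $B$ minus its mean. Then
\begin{align}
\norm{B_{\neq}(\bu,\tilde\bu)}_Y&\lesssim\norm\bu_X\norm{\tilde\bu}_X,\label{bil}\\
\norm{D_*e^{\tau DD_*}B_0(\bu,\tilde\bu)}_2&\lesssim\min\big(\tau^{-1/2},\,\tau^{-1}e^{-ch^2\tau}\big)\norm\bu_X\norm{\tilde\bu}_X .\label{mean}
\end{align}
Under the assumption of Proposition \ref{prop:lin}, $\psi_i(B(\phi_j,\phi_k))=O(h)$ unless $\{i,j,k\}=\{1,2,3\}$. In that case
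\begin{equation}\label{qi}
q_i:=\psi_i\big(B(\phi_j,\phi_k)+B(\phi_k,\phi_j)\big)=h^{1/2}\big(\gamma_i\cos\Phi_4+O(\epsilon)\big),
\end{equation}
where $|\gamma_i|\approx1$ and $\gamma_1,\gamma_3<0<\gamma_2$.
\end{prop}

\begin{prop}[Choice of the wavenumber]\label{prop:n}
Let $\lambda^*\in\Real^3$ and $\delta'>0$. If $\Ta$ is large enough, uniformly in $\eta$, there is an integer $n$ for which $s\in J$, $|\cos\Phi_4|\ge1/2$, and
\[
|\delta_j/\Lambda_j-\epsilon\lambda_j^*|\le\delta'\epsilon\qquad(j=1,2,3).
\]
\end{prop}

The last proposition concerns the system
\begin{equation}\label{triad}
\left\{\begin{aligned}
\dot\xi_1&=-(1-\beta)\xi_1+\xi_2\xi_3+\cE_1[\xi],\\
\dot\xi_2&=\alpha\,\xi_2-\xi_1\xi_3+\cE_2[\xi],\\
\dot\xi_3&=-(1+\beta)\xi_3+\xi_1\xi_2+\cE_3[\xi].
\end{aligned}\right.
\end{equation}
We call $\cE$ an \emph{$(M,\delta)$-error} if it has two properties. It sends measurable functions $\xi:\Real_+\to\Real^3$ with $|\xi|\le M$ to measurable functions bounded by $\delta$. And it preserves almost everywhere convergence. It need not be local or causal. A sequence in $\{\mathsf A,\mathsf B\}^{\mathbb N}$ is \emph{admissible} if every $\mathsf A$ is followed by $\mathsf B$.

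\begin{prop}[Chaos in the triad]\label{prop:triad}
There are positive constants $\alpha,\beta,M,\delta,\delta_*,t_*$ with the following property. For every $(M,\delta)$-error, one can associate with each admissible sequence a solution of \eqref{triad} on $\Real_+$, bounded by $M$. If two sequences differ among their first $N$ symbols, the two solutions are at distance at least $\delta_*$ at some time in $[0,Nt_*]$.
\end{prop}

\subsection{Choice of constants}

We first take $\alpha,\beta,M,\delta$ from Proposition \ref{prop:triad}. We then set
\[
\lambda^*=\big(-(1-\beta),\ \alpha,\ -(1+\beta)\big),\qquad\delta'=\delta/(4M).
\]
Finally we take $\Ta$ large and choose $n$ by Proposition \ref{prop:n}. Then $|q_i|\approx h^{1/2}$, $q_1q_3>0$ and $q_1q_2<0$.

\subsection{Proof of Theorem \ref{thm}}

Set
\[
Q_1=|q_2q_3|^{1/2},\qquad Q_2=\operatorname{sgn}(q_1)\,|q_1q_3|^{1/2},\qquad Q_3=|q_1q_2|^{1/2}.
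\]
Given a measurable $\xi$ with $|\xi|\le M$, define
\[
\bu_\xi=\sum_{j\le3}A_j\phi_j,\qquad A_j(\tau)=\frac{\epsilon h}{Q_j}\,\xi_j(\epsilon h\tau).
\]
Then $\norm{\bu_\xi}_X\lesssim\epsilon h^{1/2}$. We look for $\bu=\bu_\xi+\bz$, where for $\tau\ge0$
\begin{equation}\label{z}
\bz(\tau)=\int_0^\infty\mathcal G(\tau-\tau')B_{\neq}(\bu,\bu)\,d\tau'+\Big(0,\ 0,\ \int_0^\tau e^{(\tau-\tau')DD_*}B_0(\bu,\bu)\,d\tau'\Big).
\end{equation}
By \eqref{green}, \eqref{bil} and \eqref{mean}, the right-hand side is a bilinear map on $L^\infty(\Real_+;X)$ of norm $\lesssim h^{-1/2}\lh^2$. Since $\epsilon\lh^2\ll1$, Picard iteration gives a solution with
\[
\norm\bz_{L^\infty X}\lesssim\epsilon^2h^{1/2}\lh^2 .
\]
The iteration converges uniformly in $\xi$. By dominated convergence applied to each iterate, $\bz(\tau)$ converges for every $\tau$ when $\xi$ converges almost everywhere.

The field $\bu$ solves \eqref{main} as soon as
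\[
\partial_\tau A_i=\lambda_iA_i+\psi_i(B(\bu,\bu)),\qquad i=1,2,3 .
\]
Here the mean of the first component of $B$ is absorbed by the pressure. By Propositions \ref{prop:lin} and \ref{prop:nl},
\[
\psi_i(B(\bu,\bu))=q_iA_jA_k+O(\epsilon^2h^2)+O\big(\epsilon^3h^{3/2}\lh^3\big),\qquad\{i,j,k\}=\{1,2,3\}.
\]
In the variables $\xi$ and the time $\epsilon h\tau$, these three equations are exactly \eqref{triad}, with
\[
|\cE[\xi]|\le M\delta'+O\big(h^{1/2}+\epsilon\lh^3\big)\le\delta .
\]
So $\cE$ is an $(M,\delta)$-error. Proposition \ref{prop:triad} gives, for each admissible sequence, a solution of \eqref{main} on $\Real_+$ that is bounded in $X$, uniformly in the sequence.

Let $\mathcal K_0$ be the closure in $L^2$ of the union of these orbits. It is bounded in $H^1$, hence compact, and it is forward invariant. The amplitudes $A_j=\psi_j(\bu)$ are continuous linear functionals on $L^2$. The number of admissible words of length $N$ is at least $(3/2)^N$. So $\mathcal K_0$ contains $(3/2)^N$ orbits that separate by a distance independent of $N$ within the time
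\[
t=\frac{Nt_*}{\epsilon h\,\nu\ell^2}=\frac{Nt_*\,h\,d^2}{\epsilon\,\nu}.
\]
Therefore $h_{\rm top}(\mathcal K_0)\gtrsim\epsilon\,h^{-1}\nu/d^2$. The set $\mathcal K=\bigcap_{t\ge0}\mathcal S_t\mathcal K_0$ is compact and invariant, so it consists of smooth fields. It carries every invariant measure of $\mathcal K_0$, so it has the same entropy. \qed

\section{Linear estimates}\label{sec:res}

This section proves Proposition \ref{prop:lin}. Fix a small $c_0>0$ with $c_0\Lambda_j\le\pi/2$ for $j\le3$. We estimate the resolvent in the region
\[
\mathcal Z=\big\{\lambda:\ |\Re\lambda|\le c_0(h+|\Im\lambda|)\big\}.
\]
The small constant $\lambda_0>0$ is fixed below, independently of $h$.

\subsection{Damped harmonics and high frequencies}

\begin{lemma}\label{lem:high}
Let $\lambda\in\mathcal Z$, and let $F$ have zero mean in $\zeta$. Assume either that $|\lambda|\ge\lambda_0$, or that $F$ contains only harmonics $j\ge4$. Then
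\[
\norm{R(\lambda)F}_X\lesssim h^{-1/2}(1+|\lambda|)^{-1/2}\norm F_2 .
\]
\end{lemma}

\begin{proof}
Use the scalar product $\iint\langle\cdot,\cdot\rangle_T\,\hat r\,dy\,d\zeta$, with norm $\norm\cdot$. Derivatives that fall on the coefficients are $O(h)$, so
\[
(\cL\bu,\bu)=-\norm{D\bu}^2-\norm{\partial_\zeta\bu}^2+2\Re\iint T\theta\bar u\,\hat r+O\big(h\norm\bu_{H^1}\norm\bu\big).
\]
The third term is at most $\sqrt s\,\norm\bu^2$, and $\sqrt s<15.8$. Let $(\lambda-\cL)\bu=\mathbb PF$.

If $j\ge4$, then $\norm{\partial_\zeta\bu}^2\ge16\norm\bu^2$. For $|\lambda|\le\lambda_0$, the real part of the identity gives $\norm\bu_{H^1}\lesssim\norm F$.

If $|\lambda|\ge\lambda_0$, then $|\Im\lambda|\approx|\lambda|$, and the real and imaginary parts give
\[
\norm\bu_{H^1}^2\lesssim|\lambda|\norm\bu^2+\norm F\norm\bu,\qquad|\lambda|\norm\bu^2\lesssim h\norm\bu_{H^1}\norm\bu+\norm F\norm\bu .
\]

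In both cases $(1+|\lambda|)\norm\bu+(1+|\lambda|)^{1/2}\norm\bu_{H^1}\lesssim\norm F$, and $\lambda-\cL$ is invertible by the Fredholm alternative. In the variable $y/h$ the domain is a long strip of fixed period. Local regularity for the Stokes system on that strip gives $\norm\bu_{H^2}\lesssim\norm F$. Agmon's inequality there reads $h^{1/2}\norm\bu_\infty\lesssim\norm\bu_2^{1/2}\norm\bu_{H^2}^{1/2}$. We conclude by taking $\bv=\bu$ in \eqref{decomp}.
\end{proof}

\subsection{Marginal harmonics}

Fix $j\le3$ and $|\lambda|\le\lambda_0$. We drop the index $j$ from $m$, $S$, $\Lambda$ and $\be^\pm$.

\subsubsection{Diagonalization}
For $Z=(u,w,\theta,p,Dw,D\theta)$, the equation $(\lambda-\cL)\bu=\mathbb PF$ consists of
\begin{align*}
Du&=-jw-h\rho u,&
Dp&=-jDw-(j^2+\lambda)u+T\theta+F^u,\\
D^2w&=(j^2+\lambda)w-jp-h\rho Dw-F^w,&
D^2\theta&=(j^2+\lambda)\theta-u-D(h\rho\theta)-F^\theta .
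\end{align*}
This is a first-order system
\[
hZ'=\big(\mathsf M_0(y,\lambda)+h\mathsf M_1(y,h)\big)Z+\mathsf NF
\]
with smooth coefficients and a constant matrix $\mathsf N$. The eigenvalues $\sigma$ of $\mathsf M_0$ are given by \eqref{disp} with $K^2=j^2-\sigma^2$. The first three components of the corresponding eigenvector are
\begin{equation}\label{evec}
\big(1,\ -\sigma/j,\ (\lambda+K^2)^{-1}\big).
\end{equation}

At $\lambda=0$, $K^2$ runs over the three cube roots of $Tj^2$. So the six eigenvalues are simple. Two of them are $\pm im$. The others form a conjugate pair with negative real part and a conjugate pair with positive real part. For $\lambda_0$ small they continue analytically to $|\lambda|\le\lambda_0$, and the last four keep real parts away from zero. Differentiating \eqref{disp} gives $\partial_\lambda K^2=-2/3$ at $\lambda=0$, so
\begin{equation}\label{mlam}
m(y,\lambda)=m-\frac{\lambda}{3m}+O(\lambda^2),\qquad m(y,\lambda)\in\Real\ \text{ for }\lambda\in\Real .
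\end{equation}

We now change variables in three steps. First diagonalize $\mathsf M_0$. Next multiply each eigenvector by a smooth nonvanishing scalar, which solves a linear ODE in $y$, to remove the diagonal terms of order $h$. Finally conjugate by a matrix $I+O(h)$ to remove the off-diagonal terms of order $h$. This gives $Z=\mathsf P(y,\lambda,h)W$ with
\begin{equation}\label{W}
hW'=\operatorname{diag}(\sigma)W+f+h^2\mathsf RW,\qquad f=\mathsf P^{-1}\mathsf NF .
\end{equation}
The matrices $\mathsf P^{\pm1}$ and $\mathsf R$ are bounded in $C^\infty$ and analytic in $\lambda$.

Write $W=(W_+,W_-,W_s,W_u)$, where $W_\pm$ correspond to $\pm im(y,\lambda)$ and $W_s,W_u\in\mathbb C^2$ are the decaying and growing parts. At $\lambda=h=0$, the first two columns of $\mathsf P$ are conjugate. Their velocity parts are $\chi\be^+$ and $\bar\chi\be^-$, for a smooth nonvanishing function $\chi=\chi_j(y)$.

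We need the value of $f_+$. Let $f_+^0$ denote it at $\lambda=h=0$. For frozen coefficients, $f_+^0=0$ exactly when the forcing $Fe^{imy/h}$ admits a solution proportional to $e^{imy/h}$. On divergence-free vectors the frozen symbol is Hermitian for $\langle\cdot,\cdot\rangle_T$, with kernel $\be^+$. So this happens exactly when $\langle F,\be^+\rangle_T=0$. Differentiating the eigenvalue equation for $\mathsf M_0$ in $\lambda$ shows that $F=\chi\be^+$ gives $f_+^0=-i\partial_\lambda m$. Since $\langle\be^+,\be^+\rangle_T=2$,
\begin{equation}\label{fplus}
f_+^0=\frac{i}{6m\chi}\,\langle F,\be^+\rangle_T .
\end{equation}
For real $F$, $f_-^0$ is the complex conjugate of $f_+^0$.

\subsubsection{Boundary conditions}
Let $\lambda=0$. Take $\sigma_1=\pm im$, and let $\sigma_2,\sigma_3$ be one of the two conjugate pairs. We claim that the three vectors \eqref{evec} are independent.

If they were not, a nonzero polynomial $(c_1+c_2\sigma)(j^2-\sigma^2)+c_3$ would vanish at $\sigma_1,\sigma_2,\sigma_3$. Then $c_2\ne0$ and $\sigma_1(\sigma_2+\sigma_3)+\sigma_2\sigma_3=-j^2$. But the left-hand side has imaginary part $\pm2m\Re\sigma_2\ne0$. This proves the claim.

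The no-slip conditions are therefore equivalent to linear relations of the form
\begin{equation}\label{bc}
\begin{aligned}
y=0:&\qquad W_+=\mathsf c_0W_-+O(|W_u|),&\qquad W_s&=O(|W_-|+|W_u|),\\
y=1:&\qquad W_-=\mathsf c_1W_++O(|W_s|),&\qquad W_u&=O(|W_+|+|W_s|).
\end{aligned}
\end{equation}
The system is real, so $|\mathsf c_0|=|\mathsf c_1|=1$ at $\lambda=h=0$. After multiplying $\chi$ by a constant phase,
\[
\mathsf c_0=1+O(h+|\lambda|),\qquad \mathsf c_1=e^{2i\varphi_j}+O(h+|\lambda|).
\]
This defines $\varphi_j$.

\subsubsection{The resolvent estimate}

\begin{lemma}\label{lem:low}
Assume $|\delta_j|\lesssim\epsilon$. If $\lambda\in\mathcal Z$ and $c_0h/2\le|\lambda|\le\lambda_0$, then in harmonic $j$
\[
\norm{R(\lambda)F}_X\lesssim h^{-1/2}\lh\,\norm F_Y .
\]
\end{lemma}

\begin{proof}
By conjugation we may assume $\Im\lambda\le0$. We first drop $h^2\mathsf RW$ from \eqref{W}, and consider an arbitrary $f$ with $\norm f_Y\le1$.

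\emph{Particular solutions.} Integrate $W_+$ and $W_s$ from $y=0$, and $W_-$ and $W_u$ from $y=1$, with zero data. The components $W_s$ and $W_u$ are bounded by the convolution of $|f|$ with $h^{-1}e^{-c|y|/h}$. So they are $O(1)$ in $L^\infty$.

Write $W_+=a\,e^{iS/h}$. Then
\[
ha'=i\big(m(y,\lambda)-m\big)a+e^{-iS/h}f_+ .
\]
By \eqref{mlam}, the propagator $E$ of this equation satisfies, for $y'\le y$,
\[
|E(y,y')|\le e^{-c|\Im\lambda|(y-y')/h}.
\]
Since $|\lambda|\lesssim h+|\Im\lambda|$, the kernel $|\lambda|h^{-1}|E|$ is dominated by a convolution kernel of mass $O(1)$. In particular, $E$ has total variation $O(1)$ in $y'$. Now
\[
a(y)=h^{-1}\int_0^yE(y,y')\,e^{-iS/h}f_+\,dy' .
\]
Integrating by parts and using the oscillatory part of the $Y$ norm, we get $\norm a_\infty\lesssim h^{-1/2}$. The convolution bound gives $\norm{\lambda a}_*\lesssim1$, and then the equation gives $\norm{ha'}_*\lesssim1$. By \eqref{omega},
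\begin{equation}\label{abound}
\norm a_\infty\lesssim h^{-1/2},\qquad\norm{\lambda a}_2+\norm{ha'}_2\lesssim1,\qquad\int\omega|a'|\lesssim h^{-1/2}\lh .
\end{equation}
The same holds for $W_-$.

\emph{Homogeneous solutions.} We add six homogeneous solutions, each normalized at the wall from which it was integrated, in order to satisfy \eqref{bc}. Up to exponentially small terms, the determinant of this linear system is
\[
\mathcal D(\lambda)=1-\mathsf c_0\mathsf c_1\exp\Big(\frac{2i}h\int_0^1m(y,\lambda)\,dy\Big).
\]
If $|\Im\lambda|\ge C_1h$ with $C_1$ large, then $|\mathcal D|\ge1/2$. Otherwise $|\lambda|\lesssim h$, and \eqref{mlam} gives
\[
\mathcal D(\lambda)=1-e^{2i(\delta_j-\lambda\Lambda/h)}+O(h).
\]
The leading term vanishes only at the points $h(\delta_j+\pi\mathbb Z)/\Lambda$. These are at distance $\gtrsim h$ from the set of $\lambda$ under consideration. So $|\mathcal D|\gtrsim1$, and the six coefficients are $O(h^{-1/2})$.

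The homogeneous amplitude $a=O(h^{-1/2})E(y,0)$ satisfies \eqref{abound} too, because $\norm{E'}_1\lesssim1$ and $\norm{\lambda E}_2\lesssim h^{1/2}$. The homogeneous parts of $W_s$ and $W_u$ are boundary layers of height $O(h^{-1/2})$ and width $h$. They are $O(1)$ in $L^2$.

\emph{Conclusion.} We have shown that $\norm W_\infty\lesssim h^{-1/2}\norm f_Y$. Since $\norm{h^2\mathsf RW}_Y\lesssim h^{3/2}\norm W_\infty$, a Neumann series restores the dropped term.

The first two columns of $\mathsf P$ differ by $O(h+|\lambda|)$ from their values at $\lambda=h=0$. So $\bu$ has the form \eqref{decomp}, with amplitudes $\chi a$ that obey \eqref{abound}. The remainder $\bv$ collects $W_s$, $W_u$ and terms of size $(h+|\lambda|)|a|$. The derivative $D\bu$ is a bounded linear function of $Z$, so $D\bv$ consists of the same terms and of $ha'$. Hence $\norm\bv_{H^1}\lesssim1$ and $\norm\bv_\infty\lesssim h^{-1/2}$. This is the stated bound.
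\end{proof}

\subsection{The three eigenvalues}

Let $\Pi_j$ be the integral of $R(\lambda)/(2\pi i)$ over the circle $|\lambda|=c_0h/2$, in harmonic $j$. On this circle, the proof above also gives $\norm W_\infty\lesssim h^{-1}\norm f_\infty$. So each of the following simplifications changes $Z$ by only $O(\norm F_\infty)$ in $L^\infty$:
\begin{itemize}
\item dropping $h^2\mathsf RW$ and the particular solutions for $W_s$ and $W_u$;
\item replacing $\mathsf P$, $\mathsf c_0$ and $\mathsf c_1$ by their values at $\lambda=h=0$;
\item replacing $m(y,\lambda)$ by $m-\lambda/(3m)$.
\end{itemize}

The simplified problem can be solved explicitly. With $\Sigma(y)=h^{-1}\int_0^y(m-\frac\lambda{3m})\,dy'$,
\[
W_\pm=e^{\pm i\Sigma}\Big(C+\frac1h\int_0^ye^{\mp i\Sigma}f^0_\pm\Big),\qquad
C=\frac{e^{2i\Phi}\int_0^1e^{-i\Sigma}f^0_+-\int_0^1e^{i\Sigma}f^0_-}{h\,(1-e^{2i\Phi})},
\]
where $\Phi=\delta_j-\lambda\Lambda/h$. Inside the circle there is exactly one pole, at $\lambda_j^0=h\delta_j/\Lambda$. By \eqref{fplus}, the residue is the rank-one operator $F\mapsto\tilde\psi_j(F)\tilde\phi_j$ described as follows. Put
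\begin{equation}\label{phiW}
\tilde\chi_j=\chi_j\exp\Big(-\frac{i\lambda_j^0}h\int_0^y\frac{dy'}{3m_j}\Big)=\chi_j+O(\epsilon),\qquad
\phi_j^W=2\Re\big(\tilde\chi_j\,e^{iS_j/h}\be_j^+\big).
\end{equation}
Then $\tilde\phi_j$ is $\phi_j^W$ plus boundary layers of height $O(1)$ and width $h$, and
\begin{equation}\label{psiW}
\tilde\psi_j(F)=\iint\varpi_j(y)\,\langle F,\phi_j^W\rangle_T\,dy\,d\zeta,\qquad\varpi_j=\frac1{12\pi\Lambda_jm_j|\chi_j|^2}>0 .
\end{equation}
One integration by parts gives $\tilde\psi_j(\tilde\phi_j)=1+O(h)$.

The circle has length $O(h)$. So, as operators on $L^\infty$,
\[
\Pi_j=\tilde\psi_j(\cdot)\,\tilde\phi_j+O(h),\qquad\cL\Pi_j=\lambda_j^0\,\tilde\psi_j(\cdot)\,\tilde\phi_j+O(h^2).
\]
The first estimate also holds after applying $D$. A projection within $O(h)$ of a rank-one operator of norm $\gtrsim1$ has rank one. So the circle encloses a single simple eigenvalue. It is real, and it equals $\lambda_j^0+O(h^2)$.

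Set $\phi_j=\Pi_j\tilde\phi_j$. Then
\begin{equation}\label{approx}
\norm{\phi_j-\tilde\phi_j}_\infty+\norm{D(\phi_j-\tilde\phi_j)}_\infty\lesssim h,\qquad|\psi_j(F)-\tilde\psi_j(F)|\lesssim h\norm F_\infty .
\end{equation}
In particular $\norm{\phi_j}_X\lesssim1$. The bound on $\psi_j$ in Proposition \ref{prop:lin} follows by integrating the estimate of Lemma \ref{lem:low} over the circle.

\subsection{The Green function}

On fields with zero mean in $\zeta$, the spectrum of $\cL$ in $\mathcal Z$ is now known to be $\{\lambda_1,\lambda_2,\lambda_3\}$. Let $\Gamma_-$ and $\Gamma_+$ be the left and right components of $\partial\mathcal Z$, oriented upwards. Define
\[
\mathcal G(\tau)=\frac1{2\pi i}\int_{\Gamma_\mp}e^{\lambda\tau}R(\lambda)\,d\lambda\qquad\text{for }\pm\tau>0 .
\]
For $\tau>0$ this is $e^{\tau\cL}$ on the spectral subspace to the left of $\mathcal Z$. For $\tau<0$ it is $-e^{\tau\cL}$ on the finite-dimensional spectral subspace to the right. So $\mathcal G$ is the required Green function. Lemmas \ref{lem:high} and \ref{lem:low} give
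\[
\norm{\mathcal G(\tau)}_{Y\to X}\lesssim h^{-1/2}\lh\;e^{-c_0h|\tau|}\min\big(|\tau|^{-1/2},|\tau|^{-1}\big),
\]
and \eqref{green} follows. This proves Proposition \ref{prop:lin}.

\section{Nonlinear estimates}\label{sec:nl}

This section proves Proposition \ref{prop:nl}. In the first two subsections, $\norm\bu_X\le1$ and $\norm{\tilde\bu}_X\le1$.

\subsection{Nonzero harmonics}

Decompose $\bu$ and $\tilde\bu$ as in \eqref{decomp}. Their parts with zero mean in $\zeta$ are $O(1)$ in $L^\infty$ and in $H^1$. The Dirichlet condition gives $\norm{h\theta_0}_\infty\lesssim\norm{D_*\theta_0}_2\lesssim h^{1/2}$.

The means enter $B_{\neq}$ only through $D_*\tilde\theta_0$, $h\theta_0$ and $h\tilde\theta_0$. So the following terms are all $O(h^{1/2})$ in $L^2$, and hence $O(1)$ in $Y$:
\begin{itemize}
\item terms that contain $\bv$, $\tilde\bv$ or a mean;
\item terms that contain an explicit factor $h$;
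\item terms in which $D$ falls on an amplitude or a polarization.
\end{itemize}

What remains is a finite sum of terms $a\,e^{i(\pm S_j\pm S_k)/h}$, in harmonic $j+k$ or $|j-k|$, with $\norm a_{\mathcal A}\lesssim1$. These are bounded in $L^\infty$. To estimate their $Y$ norm, we must integrate them against $e^{\pm iS_i/h}$, where $(i,j,k)$ is a permutation of $(1,2,3)$ or of $(1,1,2)$.

By Lemma \ref{lem:res}, the total phase $\Psi$ either has no critical point or equals $\pm(S_1-S_2-S_3)$. In the second case $y_*$ is its only critical point, and it is nondegenerate. In both cases $|\Psi'|\gtrsim|y-y_*|$. Estimate the region $|y-y_*|\le h^{1/2}$ trivially and integrate by parts elsewhere. This gives
\[
\Big|\int_0^ya\,e^{i\Psi/h}\Big|\lesssim h^{1/2}\norm a_\infty+h\int_{|y'-y_*|\ge h^{1/2}}\Big(\frac{|a'|}{|y'-y_*|}+\frac{|a|}{|y'-y_*|^2}\Big)dy'\lesssim h^{1/2}\norm a_{\mathcal A}.
\]
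This proves \eqref{bil}.

\subsection{The mean flow}

By incompressibility, $B_0=-(D+2h\rho)(u\tilde\theta)_0$. Since $u$ has zero mean, $\norm{(u\tilde\theta)_0}_2\lesssim1$ and $\norm{B_0}_2\lesssim1$.

In $L^2(\hat r\,dy)$ with Dirichlet conditions, $-DD_*$ is the self-adjoint operator associated with the form $\norm{D_*\theta}^2$. This form is $\gtrsim h^2\norm\theta^2$. So $B_0$ is $O(1)$ both in $L^2$ and in the dual of the form domain. The two bounds in \eqref{mean} now follow from the spectral theorem.

\subsection{The interaction coefficients}

Boundary layers are $O(h)$ in $L^1$. So, by \eqref{psiW} and \eqref{approx},
\[
\psi_i(B(\phi_j,\phi_k))=\iint\varpi_i\,\big\langle B(\phi_j^W,\phi_k^W),\phi_i^W\big\rangle_T\,dy\,d\zeta+O(h).
\]
Unless $\{i,j,k\}=\{1,2,3\}$, either the integral in $\zeta$ vanishes or no phase is stationary. The result is then $O(h)$.

For the remaining case we use exponentials in $\zeta$. For a marginal wavevector $\bk=(m,l)$, with $m$ and $l$ of any sign, set
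\[
\kappa=\operatorname{sgn}(l)\,|\bk|,\qquad\bp(\bk)=\big(l/\kappa,\ -m/\kappa,\ T^{-1/2}\big).
\]
Then
\[
\phi_j^W=\frac12\sum_{\pm}\tilde\chi_j\,\bp(m_j,\pm j)\,e^{i(S_j/h\pm j\zeta)}+\text{c.c.}
\]
The stationary contributions come from the triad
\[
\bk_1=(m_1,1),\qquad\bk_2=(-m_2,2),\qquad\bk_3=(-m_3,-3),
\]
whose sum vanishes at $y_*$, together with its mirror image in $l$ and the conjugates of both.

Let $(a,b,c)$ be a cyclic permutation of $(1,2,3)$, and write $\bp_a=\bp(\bk_a)$. At $y_*$, the first two components of $\bp_a$ have scalar product $\Delta/\kappa_a$ with $\bk_b$, where $\Delta=-(2m_1+m_2)\ne0$. Exchanging $a$ and $b$ changes the sign of $\Delta$. Also,
\[
\langle\bp_b,\bp_c\rangle_T=\frac{\bk_b\cdot\bk_c}{\kappa_b\kappa_c}+1=\frac{\kappa_a^2-(\kappa_b-\kappa_c)^2}{2\kappa_b\kappa_c}.
\]
So the symbol of the symmetrized nonlinearity, tested against $\bp_c$, is
\[
-i\Delta\Big(\frac{\langle\bp_b,\bp_c\rangle_T}{\kappa_a}-\frac{\langle\bp_a,\bp_c\rangle_T}{\kappa_b}\Big)=\frac{-i\Delta}{\kappa_1\kappa_2\kappa_3}\,\hat\gamma_c,\qquad
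\hat\gamma_c=(\kappa_a-\kappa_b)(\kappa_a+\kappa_b-\kappa_c).
\]
The mirror image gives the same value. Since $(\kappa_1,\kappa_2,\kappa_3)=T_*^{1/6}(1,\,2^{1/3},\,-3^{1/3})$, we find
\begin{align*}
T_*^{-1/3}\hat\gamma_1&=(2^{1/3}+3^{1/3})(2^{1/3}-3^{1/3}-1)<0,\\
T_*^{-1/3}\hat\gamma_2&=(3^{1/3}+1)(3^{1/3}+2^{1/3}-1)>0,\\
T_*^{-1/3}\hat\gamma_3&=(1-2^{1/3})(1+2^{1/3}+3^{1/3})<0 .
\end{align*}

Stationary phase and \eqref{phiW} now give
\[
q_c=h^{1/2}\Big(\varpi_c(y_*)\,\hat\gamma_c\,\Re\big(\Xi\,e^{iS_*/h}\big)+O(\epsilon)\Big).
\]
Here $\Xi$ is a nonzero multiple of $(\chi_1\bar\chi_2\bar\chi_3)(y_*)$. It is smooth in $(s,\eta)$ and does not depend on $c$ or $h$. This is \eqref{qi}, with $\varphi_4=\arg\Xi$ and $\gamma_c=|\Xi|\,\varpi_c(y_*)\hat\gamma_c$. Proposition \ref{prop:nl} is proved.

\section{Choice of the axial wavenumber}

This section proves Proposition \ref{prop:n}. Let $N=\Ta^{1/4}$ and
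\[
x=s^{-1/4}=\frac1{hN}=\frac{2\pi d}{H}\,\frac nN .
\]
Then $\Phi_j=NI_j(x)+\varphi_j$ for $j=1,\dots,4$, where $I_j=xS_j(1)$ for $j\le3$ and $I_4=xS_*$.

\subsection{Independence of the phases}

\begin{lemma}\label{lem:ind}
For each $\eta\in[\sqrt\mu,1]$, the functions $I_1'',\dots,I_4''$ are linearly independent on every interval.
\end{lemma}

\begin{proof}
The function $G=|(g^{-1})'|$ extends to a positive analytic function on $(0,\infty)$. Indeed $g=(A+A'/r^2)/\Omega_1$ with $A\le0$ when $\eta<1$, and $g$ is affine when $\eta=1$. Changing variables from $y$ to $T$,
\[
S_j(1)=\frac1s\int_{\mu s}^sm_j(T)\,G(T/s)\,dT,\qquad S_*=\frac1s\int_{T_*}^s(m_1-m_2-m_3)(T)\,G(T/s)\,dT .
\]
The function $m_j$ has a square-root zero at $T=j^4$. So $S_j(1)$ continues analytically to $s>j^4/\mu$. As $s\downarrow j^4/\mu$, its second derivative blows up while its first derivative stays bounded. In the same way, $S_*$ continues to $s>81$, and its second derivative blows up as $s\downarrow81$.

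The four singular points are distinct:
\[
81/\mu>81>16/\mu>1/\mu .
\]
Continue a linear relation analytically towards smaller $s$. The coefficients of $I_3''$, $I_4''$, $I_2''$ and $I_1''$ must vanish in turn.
\end{proof}

\subsection{Equidistribution}

Since these functions are analytic, their Wronskian is nonzero at some point with $s$ in the interior of $J$. Choose a small interval $J'$ of values of $x$ around this point. We require that the Wronskian does not vanish on $J'$, and that each $\Lambda_j$ varies on $J'$ by a factor close to $1$, depending on $\delta'$ and $\lambda^*$. The same $J'$ works for nearby $\eta$. By compactness, finitely many intervals suffice, so all constants below are uniform in $\eta$.

Let $\mathbf c\in\mathbb Z^4\setminus\{0\}$. At each point of $J'$, one of the derivatives of order $0$ to $3$ of $\mathbf c\cdot I''$ is $\gtrsim|\mathbf c|$ in modulus. So the set where $|\mathbf c\cdot I''|\le|\mathbf c|N^{-1/2}$ is a union of $O(1)$ intervals of total length $O(N^{-1/6})$. It contains $O(N^{5/6})$ of our points $x$.

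On each complementary interval, the second derivative of $n\mapsto2N\,\mathbf c\cdot I(x)$ has modulus between $c|\mathbf c|N^{-3/2}$ and $C|\mathbf c|N^{-1}$. Van der Corput's second derivative test \cite[Theorem 5.9]{Tit} states that, if $\Lambda\le|f''|\le K\Lambda$ on an interval of length $O(N)$, then
\[
\Big|\sum_ne^{2\pi if(n)}\Big|\lesssim KN\Lambda^{1/2}+\Lambda^{-1/2}.
\]
Here this is $O(|\mathbf c|^{1/2}N^{3/4})$. The factor $e^{2i\mathbf c\cdot\varphi}$ has total variation $O(|\mathbf c|)$, and we remove it by partial summation. Thus
\[
\Big|\sum_{n:\ x\in J'}e^{2i\,\mathbf c\cdot\Phi}\Big|\lesssim|\mathbf c|^{3/2}N^{5/6}.
\]

The sum has $\approx N$ terms. Apply the Erd\H os--Tur\'an--Koksma inequality \cite[Chapter 2]{KN} with frequencies $|\mathbf c|\le N^{1/20}$. It shows that the points $(\Phi_1,\dots,\Phi_4)$ have discrepancy $O(N^{-1/20})$ in $(\Real/\pi\mathbb Z)^4$.

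Because $\Lambda_j$ is nearly constant on $J'$, the conclusions of Proposition \ref{prop:n} hold whenever $(\Phi_1,\dots,\Phi_4)$ lies in a certain fixed box of volume $\gtrsim\epsilon^3\approx(\log N)^{-12}$. For large $N$ this volume exceeds the discrepancy, so the box contains one of the points. \qed

\section{Chaos in the triad system}

This section proves Proposition \ref{prop:triad}. In this section $t$ is the time variable of \eqref{triad}. Set
\[
x=\xi_2,\qquad\frac{\xi_1+\xi_3}2=\sqrt E\,\cos\frac\vartheta2,\qquad\frac{\xi_1-\xi_3}2=\sqrt E\,\sin\frac\vartheta2 .
\]
When $\cE=0$, \eqref{triad} becomes
\begin{equation}\label{polar}
\dot x=\alpha x-E\cos\vartheta,\qquad\dot E=2E\,(x\cos\vartheta+\beta\sin\vartheta-1),\qquad\dot\vartheta=2(\beta\cos\vartheta-x\sin\vartheta).
\end{equation}
The strip $0\le\vartheta\le\pi$ is forward invariant, and $(x,\vartheta)\mapsto(-x,\pi-\vartheta)$ is a symmetry.

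\subsection{The return map}

Let $I_{\mathsf A}=[1.5,\,1.9]$ and $I_{\mathsf B}=[2.1,\,2.7]$. For $x$ in these intervals, let $F(x)>1$ be the solution of
\[
F-\log F=|2-x|-\log|2-x| .
\]
The function $v-\log v$ is increasing for $v>1$. Its values at $0.1$, $0.5$, $0.7$ are $2.40$, $1.19$, $1.057$. Its values at $1.3$, $1.5$, $2.1$, $2.7$, $4$ are $1.038$, $1.095$, $1.36$, $1.71$, $2.61$. Hence $1.3<F<4$, and
\begin{equation}\label{cover}
F(1.5)<2.1,\qquad F(1.9)=F(2.1)>2.7,\qquad F(2.7)<1.5 .
\end{equation}
So $I_{\mathsf A}$ is stretched across $I_{\mathsf B}$, and $I_{\mathsf B}$ is stretched across both intervals.

For a small $e_0>0$, let $\Sigma_{\mathsf A}$ and $\Sigma_{\mathsf B}$ be the rectangles
\[
\Sigma_{\mathsf S}=\{E=e_0,\ x\in I_{\mathsf S},\ 0\le\vartheta\le3\beta\}.
\]
On their images under the symmetry, we use the coordinates $(x,\vartheta)$ of the symmetric point.

\begin{lemma}\label{lem:return}
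Let $\varsigma>0$. Choose $e_0$, then $\beta$, then $\alpha$ small enough. Then the solution of \eqref{polar} that starts from $(x_0,e_0,\vartheta_0)\in\Sigma_{\mathsf A}\cup\Sigma_{\mathsf B}$ behaves as follows. It leaves $\{E=e_0\}$ transversally upwards, and next meets it transversally at a point with $|x|<0.8$. Its next meeting after that is transversal and upwards. Up to the symmetry, it takes place at a point with
\[
|x-F(x_0)|<\varsigma,\qquad0<\vartheta<2\beta .
\]
The symmetry is needed exactly when $x_0\in I_{\mathsf B}$.
\end{lemma}

\begin{proof}
\emph{The burst.} If $\alpha=\beta=\vartheta=0$, then $(x-1)^2+E$ is conserved. The solution returns to $E=e_0$ in finite time, transversally, at $x=2-x_0$. By continuous dependence, the true solution returns at $x=2-x_0+o(1)$ as $\alpha,\beta\to0$, with some $\vartheta\in[0,\pi]$. Applying the symmetry if $x_0\in I_{\mathsf B}$, we may assume that $x$ is then close to $|2-x_0|\in[0.1,0.7]$.

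\emph{Decay.} As long as $|x|\le0.8$, we have $\dot E\le-0.3E$. So $E$ drops to $\alpha^2$ in a time $O(\log(1/\alpha))$. During this time $x$ moves by $O(e_0+\alpha\log(1/\alpha))$. Call its new value $x_1$, and reset the time to $0$.

\emph{Slow growth.} As long as $E\le\alpha^2$ and $x\le5$, we have $x=x_1e^{\alpha t}+O(\alpha)$. Let $\vartheta_x=\arctan(\beta/x)$. Then
\[
\dot\vartheta=-2\sqrt{x^2+\beta^2}\,\sin(\vartheta-\vartheta_x),\qquad\dot E=2E\Big(\sqrt{x^2+\beta^2}\,\cos(\vartheta-\vartheta_x)-1\Big).
\]
Since $\vartheta\in[0,\pi]$ and $\beta/6\le\vartheta_x\le\pi/2$, the difference $\vartheta-\vartheta_x$ stays away from $\pm\pi$. Therefore $|\vartheta-\vartheta_x|\le C_\beta(e^{-ct}+\alpha)$. Integrating the equation for $E$ gives
\[
\alpha\log\frac E{\alpha^2}=2\int_{x_1}^x\big(\sqrt{v^2+\beta^2}-1\big)\frac{dv}v+O_\beta(\alpha).
\]
For $\beta=0$, the integral equals $(x-\log x)-(x_1-\log x_1)$. Recall also that $E$ decreases while $x\le0.8$. So $E$ first returns to $\alpha^2$ at a point $x$ that is as close to $F(x_0)$ as we wish. At that time $0<\vartheta<\beta$.

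\emph{Exit.} While $x\ge1.2$, the strip $0<\vartheta<2\beta$ is forward invariant, and $\dot E\ge0.3E$ in it. So $E$ reaches $e_0$ in a time $O(\log(1/\alpha))$. During this time $x$ moves by $O(e_0+\alpha\log(1/\alpha))$.
\end{proof}

We fix $\varsigma$ so small that the strict inequalities \eqref{cover} hold for the true return map, and so that $x>1.2$ at each return. This fixes $e_0$, $\beta$ and $\alpha$.

By compactness, the arcs of trajectory in Lemma \ref{lem:return} have durations in an interval $[t_-,t_+]$ with $t_->0$. They lie in a ball of radius $M-1$. All their crossings of $\{E=e_0\}$ are transversal. So there is $\delta>0$ such that these conclusions persist, with slightly larger bounds, when $\cE$ is replaced by any measurable function $f(t)$ with $|f|\le\delta$. The arc and its return time depend continuously on the initial point, on the initial time, and on $f$ in the weak-$*$ topology.

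\subsection{Realization of all admissible sequences}

Fix an admissible sequence $(\mathsf S_i)_{i\ge0}$. Consider the set
\[
\mathcal C=\prod_{i\ge0}\big(I_{\mathsf S_i}\times[0,3\beta]\big)\ \times\ \big\{f\in L^\infty(\Real_+;\Real^3):\ |f|\le\delta\big\},
\]
with the product topology and the weak-$*$ topology. It is convex, compact and metrizable.

Given a point $((x_i,\vartheta_i)_i,f)\in\mathcal C$, we build a piecewise continuous path $\xi$. Let $t_0=0$. At time $t_i$, start from the point with coordinates $(x_i,\vartheta_i)$. Take it on $\Sigma_{\mathsf S_i}$ if an even number of symbols $\mathsf B$ precede $\mathsf S_i$, and on the symmetric rectangle otherwise. Solve \eqref{triad} with $f$ in place of $\cE$ up to the return time, which we call $t_{i+1}$. Let $(\hat x_i,\hat\vartheta_i)$ be the coordinates of the return point.

Define a map from $\mathcal C$ to itself by
\[
x_i\mapsto\operatorname{proj}_{I_{\mathsf S_i}}\big(x_i\mp(\hat x_i-x_{i+1})\big),\qquad\vartheta_0\mapsto\beta,\qquad\vartheta_{i+1}\mapsto\hat\vartheta_i,\qquad f\mapsto\cE[\xi].
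\]
Here $\operatorname{proj}$ is the nearest-point projection. The sign is $-$ if $\mathsf S_i=\mathsf A$ and $+$ if $\mathsf S_i=\mathsf B$. Convergence in $\mathcal C$ implies almost everywhere convergence of $\xi$, so the map is continuous. By the Schauder--Tychonoff theorem it has a fixed point.

If $x_i$ were an endpoint of $I_{\mathsf S_i}$, then \eqref{cover} and admissibility would show that the map moves it strictly inwards. So at the fixed point each $x_i$ is an interior point, and hence $\hat x_i=x_{i+1}$. Also $\hat\vartheta_i=\vartheta_{i+1}$ and $f=\cE[\xi]$. Thus $\xi$ is continuous and solves \eqref{triad}.

It remains to check separation. Each of these solutions meets $\{E=e_0,\ |x|\ge1\}$ exactly at its times $t_i$, and it does so with uniform transversality. Suppose that two of them stay within a small distance $\delta_*$ on $[0,N(t_++1)]$. Then each crossing of one is matched by a nearby crossing of the other, in the same order. Since $I_{\mathsf A}$ and $I_{\mathsf B}$ are disjoint, their first $N$ symbols agree. This proves Proposition \ref{prop:triad} with $t_*=t_++1$. \qed

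\appendix

\section{Relaxation at small Taylor number}\label{app}

We prove Proposition \ref{prop:small}. Use \eqref{main} with $\ell=1/d$, so that $h=1$ and $s=\Ta$. We do not impose any parity in $\zeta$, and the period is $H/d$.

The angular momentum $\Gamma=rU^\varphi$ solves
\[
\partial_t\Gamma+U\cdot\nabla\Gamma=\nu\big(\Delta-\tfrac2r\partial_r\big)\Gamma .
\]
Testing against powers of its truncations shows that the excess of $\Gamma$ outside the interval between its two wall values tends to zero in $L^4$. These wall values differ by $|A|(R_2^2-R_1^2)$. So the part of $\theta$ that exceeds a constant $C(\mu)$ tends to zero in $L^4$. Hence
\[
\norm{\theta^2}_2\lesssim\norm\theta_2+o(1)\qquad\text{as }\tau\to\infty .
\]

Now estimate $(u,w)$ and $\hat r\theta$ in $L^2(\hat r\,dy\,d\zeta)$. The transport terms cancel, and Poincar\'e's inequality gives
\[
\frac d{d\tau}\norm{(u,w)}+c\norm{(u,w)}\le C\,\Ta\,\norm{\hat r\theta}+o(1),\qquad
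\frac d{d\tau}\norm{\hat r\theta}+c\norm{\hat r\theta}\le\norm{(u,w)} .
\]
If $C\,\Ta<c^2$, both norms tend to zero. \qed

\end{document}
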